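\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bT{\mathbb{T}}
\def\bG{\mathbf{G}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cGL{\mathcal{GL}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\fL{\mathfrak{L}}
\def\fg{\mathfrak{g}}
\def\fgl{\mathfrak{gl}}
\def\ft{\mathfrak{t}}
\def\fv{\mathfrak{v}}
\def\d{\partial}
\def\co{\colon}
\def\CFK{\mathit{CFK}}
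\def\HFKhat{\widehat{\mathit{HFK}}}
\def\ev{\mathrm{ev}}
\def\odd{\mathrm{odd}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title[Enough concordance homomorphisms]{Enough concordance homomorphisms from knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local equivalence group of knot-like complexes over the full ring $\Q[U,V]$ is isomorphic to $\Z^\infty\oplus(\Z/2\Z)^\infty$. Every class which is not killed by two is detected by an integer-valued homomorphism. As applications, we split the smooth concordance group and show that knot Floer homology bounds the divisibility of a concordance class. The proof uses the invariant theory of supergroups and requires coefficients of characteristic zero.
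\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The knot Floer complex of Ozsv\'ath-Szab\'o \cite{OSknots} and Rasmussen \cite{Ras}, taken up to local equivalence, defines a homomorphism from the smooth concordance group $\cC$ to a group of chain complexes over a polynomial ring in two variables \cite{Homsurvey, KimPark, Zemke, Sato}. The invariants $\tau$, $\varepsilon$, $\nu^+$, $V_i$, and $\Upsilon$ all factor through this group. Dai-Hom-Stoffregen-Truong \cite{DHST} classified local equivalence classes modulo $UV$, extracted homomorphisms $\varphi_j\co\cC\to\Z$, and asked about the group structure. Over the full ring one has neither their classification nor their total order, and the group has been regarded as too complicated to study \cite[Section 3]{HomICM}.

In this paper we determine the full group with rational coefficients. Let $\fL$ be the local equivalence group of knot-like complexes over $\Q[U,V]$.

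\begin{theorem}\label{thm:main}
There is an isomorphism
\[ \fL\cong\Z^\infty\oplus(\Z/2\Z)^\infty, \]
where both direct sums are countably infinite.
\end{theorem}

\noindent
Thus $\fL$ has no odd torsion, no elements of order four, and no nonzero divisible subgroup. We deduce this from the existence of enough homomorphisms to $\Z$. For $a\in\fL$, let $\rk(a)$ be the smallest number of generators of a complex representing $a$.

\begin{theorem}\label{thm:detect}
Let $a\in\fL$, and suppose that $2a\neq0$. Then there is a homomorphism $\varphi\co\fL\to\Z$ with $\varphi(a)\neq0$ and
\[ |\varphi(b)|\leq\tfrac12(\rk(b)-1)\quad\text{for all }b\in\fL. \]
\end{theorem}

\subsection{Properties of the homomorphisms}
Like the $\varphi_j$, our homomorphisms come from signed counts of arrows. Every class in $\fL$ has a unique smallest representative, which we call its minimal complex. The simplest of the counts is the following.

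\begin{proposition}\label{prop:psi}
Let $C$ be the minimal complex of $a\in\fL$. Write $C/V$ as a direct sum of $\Q[U]$ and complexes of the form $\d y=U^jz$. Let $\psi_j(a)$ be the number of summands with exponent $j$, counted with the sign $(-1)^{\gr_U(z)}$. Then $\psi_j\co\fL\to\Z$ is a homomorphism.
\end{proposition}

The homomorphisms of Theorem \ref{thm:detect} come from counting the arrows of other differentials, which need not be visible in $\d$. They detect classes missed by both $\Upsilon$ and local equivalence modulo $UV$.

\begin{example}
Consider the following variant of a complex from \cite{OSS}, in which $y_0$ has bigrading $(0,0)$:
\[ \d w=U^2y_++V^2y_-,\quad \d y_+=V^2z,\quad \d y_-=-U^2z,\quad \d y_0=UVz. \]
Its class $a$ is trivial modulo $UV$ and has $\Upsilon\equiv0$. Projection to $y_0$ is a local map to $\Q[U,V]$, but there is no local map in the other direction. Hence $a\neq-a$, and Theorem \ref{thm:detect} applies.
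\end{example}

\subsection{Topological applications}
A knot $K$ has trivial class in $\fL$ exactly when $V_0(K)=V_0(-K)=0$. Here and below, all Floer invariants have rational coefficients. Define the subgroup
\[ \cC_0=\{K\in\cC\mid V_0(2K)=V_0(-2K)=0\}. \]

\begin{theorem}\label{thm:split}
There is a splitting $\cC\cong\cC_0\oplus\Z^\infty$. More generally, every subgroup $\mathcal{A}\subset\cC$ is the direct sum of $\mathcal{A}\cap\cC_0$ and a free abelian group.
\end{theorem}

\noindent
In particular, the single inequality $V_0(2K)>0$ implies that $K$ has infinite order, and that $K$ is detected by a homomorphism $\cC\to\Z$. Moreover, if the image of a subgroup of $\cC$ in $\fL$ has infinite rank, then that subgroup has a $\Z^\infty$ summand.

We also obtain restrictions on divisibility and torsion.

\begin{theorem}\label{thm:div}
Let $K$ be a knot with $V_0(K)+V_0(-K)>0$.
\begin{enumerate}
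\item Suppose that $K$ is concordant to $nJ$ for a knot $J$ and $n\geq1$. Then either $2n+1\leq\dim\HFKhat(K)$, or else $n$ is odd and $K\in\cC_0$. In particular, $K$ lies in no divisible subgroup of $\cC$.
\item We have $V_0(nK)+V_0(-nK)>0$ for every odd $n$. If $K\notin\cC_0$, then this holds for every $n\neq0$.
\end{enumerate}
\end{theorem}

\subsection{Remarks}
The proof does not classify complexes. We forget their differentials, and keep only the linear maps which exhibit one minimal complex as a summand of the tensor product of two others. We then degenerate these maps until their symmetries form a supergroup with reductive even part. The odd symmetries of square zero are new differentials, and counting their arrows gives additive functions. Taking their homology reduces dimension, which allows an induction. If all of the resulting functions vanish on $a$, then $2a$ is represented by a module with one-dimensional homology, and we show that this module is itself one-dimensional.

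Several ideas come from elsewhere. Our arrow counts are modeled on those of \cite{DHST}. Minimal representatives appear in related settings in \cite{LewarkLobb, Zhou, Lipshitz}. Lipshitz \cite{Lipshitz} found $\Z^\infty$ summands and $(\Z/2\Z)^\infty$ subgroups in Khovanov local equivalence groups, and our elements of order two are adapted from his. The homology functors we use are those of Duflo-Serganova \cite{GHSS}. Modules with one-dimensional homology are analogues of Dade's endotrivial modules \cite{Dade}, studied for Lie superalgebras by Talian \cite{Talian}; for their relation to line bundles, compare \cite{BBC}. Lemma \ref{lem:lift} is in the spirit of Schrijver's theorem on contractions of tensors \cite{Schrijver}.

We stress that \cite{DHST}, like most of the literature, works over $\F_2$. Our arguments do not apply over $\F_2$, and we make no claim about that case.

\subsection*{Organization}
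Section \ref{sec:background} collects the input from Floer theory, and Section \ref{sec:minimal} introduces minimal complexes. In Section \ref{sec:systems}, we pass to linear algebra and prove Proposition \ref{prop:psi}. Section \ref{sec:super} contains the results we need on supergroups. We prove Theorems \ref{thm:main} and \ref{thm:detect} in Section \ref{sec:homs}, and Theorems \ref{thm:split} and \ref{thm:div} in Section \ref{sec:apps}. Section \ref{sec:further} lists some questions.

\section{Background on knot Floer homology}\label{sec:background}
Let $\cR=\Q[U,V]$, with the bigrading $\gr=(\gr_U,\gr_V)$ given by $\gr(U)=(-2,0)$ and $\gr(V)=(0,-2)$. We use the definition of \cite[Section 3]{DHST}, without the relation $UV=0$.

\begin{definition}
A finitely generated, free, bigraded $\cR$-complex $C$ with differential of bidegree $(-1,-1)$ is \emph{knot-like} if $H_*(C/U)$ has rank one over $\Q[V]$, with its tower in $\gr_U=0$, and $H_*(C/V)$ has rank one over $\Q[U]$, with its tower in $\gr_V=0$.

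A \emph{local map} is a bigrading-preserving $\cR$-linear chain map which becomes a quasi-isomorphism over the fraction field of $\cR$. Two complexes are \emph{locally equivalent} if there are local maps between them in both directions.
\end{definition}

The local equivalence classes of knot-like complexes form a countable abelian group $\fL$ under tensor product, with inverses given by duals.

Ozsv\'ath-Szab\'o \cite{OSknots} define the knot Floer complex over $\Z$; see also \cite{AM} for orientations. Tensoring with $\Q$ and passing to two-variable notation gives a knot-like complex $\CFK(K)$, well defined up to homotopy equivalence. We need three standard facts.
\begin{enumerate}
\item The complex $\CFK(K)$ has a model with $\dim\HFKhat(K)$ generators.
\item We have $\CFK(K_1\#K_2)\simeq\CFK(K_1)\otimes\CFK(K_2)$ and $\CFK(-K)\simeq\CFK(K)^\vee$ \cite[Theorem 7.1 and Section 3.5]{OSknots}.
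\item Let $-2V_0(K)$ be the largest $n$ for which $H_*(\CFK(K))$ has a nontorsion class in bigrading $(n,n)$. Then $V_0(K)\geq0$, with equality if $K$ is slice. Indeed, by \cite[Section 4]{OSknots}, $2V_0(K)$ is a difference of correction terms of large surgeries on the unknot and on $K$, and correction terms are homology cobordism invariants \cite{OSabs}.
\end{enumerate}
A local map $\cR\to\CFK(K)$ exists exactly when $V_0(K)=0$. As in \cite{Homsurvey}, we conclude:

\begin{proposition}\label{prop:conc}
The assignment $K\mapsto[K]=[\CFK(K)]$ is a homomorphism $\cC\to\fL$. Its kernel consists of the knots with $V_0(K)=V_0(-K)=0$.
\end{proposition}

\section{Minimal complexes and their properties}\label{sec:minimal}
It costs nothing to work over more general rings. Let $R$ be a polynomial ring in finitely many variables over a subfield $k\subset\C$. Suppose that $R$ is bigraded, that the bidegrees of the variables lie in an open half-plane bounded by a line through the origin, and that their first coordinates are even. We call the first coordinate of a bigrading the \emph{degree}; its parity determines all Koszul signs.

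Complexes will be free, finitely generated, and bigraded, with differentials of a fixed bidegree whose first coordinate is odd. Chain maps preserve the bigrading. We consider only complexes of \emph{generic rank one}, meaning that their homology over the fraction field is one-dimensional and even. Their local equivalence classes form an abelian group $\fL(R)$. A knot-like complex has generic rank one, by semicontinuity and the Euler characteristic. Thus $\fL\subset\fL(\cR)$.

For a $\Z/2\Z$-graded vector space $X$ and an even endomorphism $f$, write
\[ \str f=\operatorname{tr}(f|X_\ev)-\operatorname{tr}(f|X_\odd),\qquad \sdim X=\str 1_X. \]
Let $\widehat C$ be the bigraded vector space obtained from $C$ by setting all variables to zero. A chain map $f\co C\to C$ acts on homology over the fraction field by a scalar $c(f)$. By the Hopf trace formula, $c(f)$ is the supertrace of $f$ over $R$. This has bidegree zero, so
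\begin{equation}\label{eq:hopf}
c(f)=\str\widehat f\in k.
\end{equation}

\begin{definition}
A complex of generic rank one is \emph{minimal} if it is indecomposable.
\end{definition}

\begin{lemma}\label{lem:minimal}
If $C$ is minimal, then every chain map $f\co C\to C$ with $c(f)=0$ is nilpotent. Each $a\in\fL(R)$ contains a minimal complex $C_a$, which is unique up to isomorphism and is a summand of every complex representing $a$.
\end{lemma}

\begin{proof}
Graded summands of free modules are free. Thus every complex is a sum of indecomposable complexes. Exactly one summand has homology over the fraction field, and this summand is locally equivalent to the whole complex.

The endomorphisms of a minimal complex form a finite-dimensional algebra with no nontrivial idempotents, so each is invertible or nilpotent. This gives the first claim. If $c(f)\neq0$, then $f$ is not nilpotent, so it is invertible. Hence local maps in both directions between two minimal complexes are isomorphisms.
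\end{proof}

We set $\rk(a)=\dim\widehat C_a$. The differential of a minimal complex vanishes on $\widehat C_a$, since otherwise an acyclic summand splits off. If $a\in\fL$, then $C_a$ is knot-like: it is a summand of a knot-like complex, and it contains both towers because its Euler characteristic is one. The normalization of the towers then shows that
\begin{equation}\label{eq:rankone}
a\in\fL\ \text{ and }\ \rk(a)=1\quad\Longrightarrow\quad a=0.
\end{equation}

\begin{example}\label{ex:torus}
The torus knot $T_{n,n+1}$ has a staircase complex \cite{OSlens}, with one horizontal arrow of each length $1,\dots,n-1$, all ending at even generators (see \cite[Section 1.1]{DHST}). A staircase is the minimal free resolution of an ideal. Its homology is therefore indecomposable, and it has no acyclic summand. Hence it is minimal, and $\psi_j(T_{n,n+1})$ equals $1$ for $j<n$ and $0$ for $j\geq n$.
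\end{example}

\begin{example}\label{ex:bowtie}
The following complexes are adapted from the bowtie complexes of \cite{Lipshitz}. For $n\geq1$, define $B_n$ by
\begin{gather*}
\d w=U^{2n}y_++U^nV^ny_0+V^{2n}y_-,\\
\d y_+=V^{2n}z,\qquad \d y_0=-2U^nV^nz,\qquad \d y_-=U^{2n}z,
\end{gather*}
with $\gr(y_0)=(0,0)$, $\gr(y_\pm)=\pm(2n,-2n)$, and $\gr(z)=-\gr(w)=(2n-1,2n-1)$. This is knot-like, with both towers generated by $y_0$.

For grading reasons, an endomorphism of $B_n$ multiplies each generator by a scalar, except that it may also add a multiple of $z$ to $w$. The chain map condition forces the five scalars to agree, so $B_n$ is minimal. Hence the classes $[B_n]$ are distinct and nonzero. For suitable signs, the assignment
\[ w\mapsto\pm z^*,\quad y_\pm\mapsto y_\mp^*,\quad y_0\mapsto-2y_0^*,\quad z\mapsto\pm w^* \]
is an isomorphism $B_n\cong B_n^\vee$. Thus each $[B_n]$ has order two.
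\end{example}

\section{Systems and their properties}\label{sec:systems}
In this section, vector spaces are complex, finite-dimensional, and $\Z/2\Z$-graded, and we use the Koszul sign rule. A $\Z$-graded space has the parity of its grading. If $N$ is its degree operator, we set
\[ \chi'(X)=\str N=\sum_n(-1)^nn\dim X^n. \]
For an even automorphism $g$, let $\Ber(g|X)=\det(g|X_\ev)/\det(g|X_\odd)$.

\subsection{Homological operators}
An odd operator $x$ on $X$ is \emph{homological} if $x^2$ is diagonalizable. In this case $x$ is a differential on $X^\circ=\ker x^2$. Define
\[ H_x(X)=H_*(X^\circ,x),\qquad \delta_x(X)=\sdim x(X^\circ). \]
Thus $\delta_x$ is a signed count of the arrows of $x$. We let $x$ act on tensor products by $x\otimes1+1\otimes x$, and on duals in the usual way.

\begin{lemma}\label{lem:homological}
Let $x$ be homological on $X$ and $Y$.
\begin{enumerate}
\item The functor $H_x$ commutes with tensor products and duals. It preserves the supertraces of even maps commuting with $x$.
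\item We have $\delta_x(X^*)=-\delta_x(X)$ and
\[ \delta_x(X\otimes Y)=\delta_x(X)\sdim Y+\delta_x(Y)\sdim X. \]
\item If $g$ is even and $gxg^{-1}=\zeta x$ with $\zeta\in\C^*$, then
\[ \Ber(g|X)^2=\zeta^{2\delta_x(X)}\Ber(g|H_x(X))^2. \]
\item If $X$ is $\Z$-graded, $x$ has degree $m$, and $x^2=0$, then
\[ \chi'(X)=\chi'(H_x(X))+m\,\delta_x(X). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(X,x)$ is a sum of lines and of indecomposable planes, on each of which $x^2$ is a scalar. The identity of such a plane has the form $xs+sx$, so any tensor product involving a plane has no homology. A tensor product of two planes also has $\delta_x=0$. This is immediate if $x^2=0$ on both. Otherwise one factor, and hence the product, is isomorphic to its own parity shift. Dualizing reverses each arrow. This proves (2) and the first part of (1).

For the remaining claims, write $X=X^\circ\oplus x^2X$. The map $x$ gives odd isomorphisms $X^\circ/\ker x\to x(X^\circ)$ and $x^2X\to x^2X$. These imply the statement about supertraces, as well as (4). In (3), the first isomorphism gives $\Ber(g|X^\circ)=\zeta^{\delta_x(X)}\Ber(g|H_x(X))$. Let $\dim x^2X=2d$. The two halves of the second isomorphism show that $\Ber(g|x^2X)$ equals both $\zeta^d$ and $\zeta^{-d}$, so its square is one.
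\end{proof}

\subsection{Systems}
Let $S$ be a finite subset of an abelian group. Suppose we are given $\Z$-graded spaces $E_a$ for $a\in S$, together with maps of degree zero
\[ p_{a,b}\co E_a\otimes E_b\to E_{a+b},\qquad i_{a,b}\co E_{a+b}\to E_a\otimes E_b \]
whenever $a,b,a+b\in S$. A \emph{word} is a tensor product of the $E_a$ and their duals. A \emph{contraction} is a map between words which is built from the $p_{a,b}$, the $i_{a,b}$, permutations of factors, evaluations, and coevaluations, using compositions, tensor products, and linear combinations.

\begin{definition}\label{def:system}
These data form a \emph{system} $\cE$ on $S$ if:
\begin{enumerate}
\item[(S1)] $p_{a,b}\,i_{a,b}=1$ whenever these maps are defined;
\item[(S2)] for each word $X$, the supertrace is a unital algebra homomorphism on the contractions $X\to X$;
\item[(S3)] for each contraction $f\co E_a\to E_a$, the map $f-\str f$ is nilpotent.
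\end{enumerate}
A function $\varphi\co S\to\Z$ is \emph{additive} if $\varphi(a+b)=\varphi(a)+\varphi(b)$ whenever $a,b,a+b\in S$.
\end{definition}

\noindent
Note that (S2) includes the condition $\sdim E_a=1$.

\begin{lemma}\label{lem:tosystem}
For each finite $S\subset\fL(R)$, there is a system on $S$ with $E_a=\widehat C_a\otimes_k\C$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:minimal}, $C_{a+b}$ is a summand of $C_a\otimes C_b$. Let $p_{a,b}$ and $i_{a,b}$ be the reductions of the projection and the inclusion. Every contraction is a complex linear combination of reductions of chain maps, so \eqref{eq:hopf} gives (S2). The kernel of $c$ on $\End(C_a)$ is a nil ideal in a finite-dimensional algebra. It is therefore nilpotent, and remains so over $\C$. This gives (S3).
\end{proof}

The next lemma is the source of all of our homomorphisms.

\begin{lemma}\label{lem:additive}
For any system, the function $a\mapsto\chi'(E_a)$ is additive.
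\end{lemma}

\begin{proof}
Let $e=i_{a,b}\,p_{a,b}$, and let $f_1\co E_a\to E_a$ and $f_2\co E_b\to E_b$ be its two partial supertraces. These are contractions of supertrace $\sdim E_{a+b}=1$. By (S3), they are unipotent on each graded piece. Hence
\begin{align*}
\chi'(E_{a+b})&=\str\big((N\otimes1+1\otimes N)e\big)\\
&=\str(Nf_1)+\str(Nf_2)=\chi'(E_a)+\chi'(E_b).\qedhere
\end{align*}
\end{proof}

\begin{definition}
A \emph{differential} on a system $\cE$ is a collection $y$ of square-zero operators on the $E_a$, all of the same odd degree, which commute with the $p_{a,b}$ and $i_{a,b}$.
\end{definition}

\begin{lemma}\label{lem:count}
If $y$ is a differential on $\cE$, then the spaces $H_y(E_a)$ form a system $H_y(\cE)$. The function $a\mapsto\delta_y(E_a)$ is additive, and
\[ |\delta_y(E_a)|\leq\tfrac12(\dim E_a-1). \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:homological} (1), every contraction for $H_y(\cE)$ is induced by one for $\cE$, and supertraces are preserved. Thus $H_y(\cE)$ is a system. Additivity follows from Lemma \ref{lem:homological} (4) and from Lemma \ref{lem:additive}, applied to both systems. Since $H_y(E_a)\neq0$, the rank of $y$ on $E_a$ is at most $\frac12(\dim E_a-1)$.
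\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:psi}]
Take the system of Lemma \ref{lem:tosystem} on $\{a,b,a+b\}$. The Bockstein spectral sequence of $C_a/V$ starts at $\widehat C_a$, and its differential $d_j$ has degree $2j-1$ and records the summands $\d y=U^jz$. It is natural and compatible with tensor products. By induction and Lemma \ref{lem:count}, the $j$th pages form a system on which $d_j$ is a differential. Its signed count of arrows is $\psi_j$.
\end{proof}

\section{Characterization of trivial modules up to projective summands}\label{sec:super}
We describe supergroups by their Harish-Chandra pairs \cite{CCF}. A \emph{quasireductive supergroup} $\cG$ consists of a complex reductive group $G$ with Lie algebra $\fg$, a finite-dimensional representation $\fv$ of $G$, and an equivariant quadratic map $h\co\fv\to\fg$ with $h(x)\cdot x=0$. A \emph{module} is a finite-dimensional $\Z/2\Z$-graded representation $X$ of $G$, with an equivariant linear action of $\fv$ by odd operators such that $x^2=h(x)$. Module maps are even. A vector is \emph{invariant} if it is fixed by $G$ and killed by $\fv$.

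Modules have tensor products and duals. If $Q$ is projective, then so is $Q\otimes X$ for every $X$. So is $Q^*$, being a summand of $Q^*\otimes Q\otimes Q^*$.

We call $x\in\fv$ \emph{homological} if $h(x)$ is semisimple. It then acts homologically on every module. Throughout this section $G$ is connected. We will prove the following two statements.

\begin{proposition}\label{prop:proj}
If $H_x(X)=0$ for every nonzero homological $x\in\fv$, then $X$ is projective.
\end{proposition}

\noindent
This criterion is proposed in \cite[Section 10]{GHSS}; see also \cite{SV} for special cases. We need it for arbitrary $\cG$, so we include a proof.

\begin{theorem}\label{thm:trivial}
Suppose that $\fv$ contains a nonzero homological element, and that some cocharacter $\gamma$ of $G$ has no zero weight on $\fv$. Let $M$ be a module such that, for every nonzero homological $x$:
\begin{enumerate}
\item[(a)] $H_x(M)$ is an even line;
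\item[(b)] $\delta_x(M)=0$;
\item[(c)] every $g\in G$ with $gx\in\C x$ acts trivially on $H_x(M)$.
\end{enumerate}
Then $M$ is the direct sum of the trivial module $\C$ and a projective module.
\end{theorem}

If $\fv=0$, then all modules are projective, so assume $\fv\neq0$ and let $\bP=\bP(\fv)$. Choose a maximal torus $T$ with Lie algebra $\ft$, containing $\gamma$ when $\gamma$ is given. Choose a maximal compact subgroup $G_c$ containing the compact form $T_c$ of $T$. Give $\fv$ and all modules $G_c$-invariant Hermitian metrics for which the even and odd parts are orthogonal. Write $*$ for adjoints, and for the corresponding antilinear involution of $\fg$. Define subsets $Z_0\subset Z_T\subset Z$ of $\bP$ by
\[ Z_0=\{h(x)=0\},\qquad Z_T=\{h(x)\in\ft\},\qquad Z=\{[h(x),h(x)^*]=0\}. \]
The first two are projective varieties, with their reduced structures, and $Z=G_c\cdot Z_T$ is compact. Every point of $Z$ is homological, and every nonzero homological element is $G$-conjugate to one lying over $Z_T$. Since $h(x)x=0$, we have
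\begin{equation}\label{eq:Z}
[x]\in Z\iff h(x)^*x=0\iff h(x)^*x\in\C x.
\end{equation}
Indeed, a normal operator has the same kernel as its adjoint, an element of $\fg$ killing $x$ commutes with $h(x)$, and $h(x)^*x$ is orthogonal to $x$.

\subsection{A Dolbeault complex}
We use a version of the localization argument from equivariant cohomology \cite[Chapter 7]{BGV}. For a module $X$, let
\[ \Omega^n(X)=\bigoplus_j\Omega^{0,j}\big(\bP;\cO(n-j)\otimes X\big)^{G_c}. \]
We view its elements as smooth $X$-valued forms on $\fv\setminus0$. The \emph{parity} of such a form is the sum of $j$ and its parity in $X$. Koszul signs refer to this parity, and not to $n$. The \emph{leading term} of a form is its component with $j=0$.

Each $A\in\operatorname{Lie}(G_c)$ generates a vector field on $\fv$. Extend this assignment complex linearly to $\fg$, and write the result as $A'+A''$, where
\[ A'=\sum_l(Ax)_l\frac{\d}{\d x_l},\qquad A''=-\sum_l\overline{(A^*x)_l}\,\frac{\d}{\d\bar x_l}. \]
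Write $h(x)=\sum h_\alpha(x)A_\alpha$ in a basis of $\fg$, and set $\Xi=\sum h_\alpha A_\alpha''$. This defines an invariant section of $T^{0,1}\bP\otimes\cO(2)$, whose zero set is $Z$ by \eqref{eq:Z}. Define
\[ D=\bar\d-\iota_\Xi+x\co\Omega^n(X)\to\Omega^{n+1}(X), \]
where the last term is the action of the point $x\in\fv$ on $X$.

The operator $D$ is an odd derivation for the products $\Omega(X)\otimes\Omega(Y)\to\Omega(X\otimes Y)$. To see that $D^2=0$, let $\omega$ be an invariant $(0,j)$-form. Cartan's formula gives $A\omega=A'\omega+[\bar\d,\iota_{A''}]\omega$, where $A'$ differentiates the coefficients of $\omega$. The $h_\alpha$ are holomorphic, and $\sum h_\alpha A'_\alpha=0$ because $h(x)x=0$. Therefore $[\bar\d,\iota_\Xi]\omega=h(x)\omega=x^2\omega$, and so $D^2=0$.

\begin{lemma}\label{lem:poly}
Let $\omega\in\Omega^n(X)$ with $n\geq0$, and suppose that $D\omega$ has no components with $j>0$. Then $\omega=q+D\eta$, where $q\co\fv\to X$ is a $G$-equivariant homogeneous polynomial of degree $n$.
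\end{lemma}

\begin{proof}
The top component $\omega_j$ is $\bar\d$-closed. If $0<j\leq\dim\bP$, then $H^j(\bP;\cO(n-j))=0$. Thus $\omega_j=\bar\d\eta$, and after averaging we may assume $\eta$ is invariant. Subtracting $D\eta$ lowers $j$. When $j=0$, we are left with an invariant holomorphic section of $\cO(n)\otimes X$.
\end{proof}

Let $s=x^*/|x|^2\in\Omega^{-1}(\End X)$, and let $\beta\in\Omega^{-1}(\C)$ be the metric dual of $\Xi$. Then
\[ u=Ds\qquad\text{and}\qquad b=-D\beta \]
are even and closed, with leading terms $\Delta_x=(xx^*+x^*x)/|x|^2$ and $|\Xi|^2$. For $[x]\in Z$, the operator $x^2$ is normal, so $X=X^\circ\oplus x^2X$ is an orthogonal decomposition. It follows that
\begin{equation}\label{eq:hodge}
\ker\Delta_x\cong H_x(X)\qquad\text{for }[x]\in Z.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
By \eqref{eq:hodge}, the leading term of $u+b$ is positive definite everywhere, so $u+b$ is invertible. Every closed $\omega\in\Omega(X)$ then equals $D\big((u+b)^{-1}(s-\beta)\omega\big)$.

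Consider an extension $0\to X\to Y\to\C\to0$, and choose an even $G$-fixed lift $v\in Y$ of $1$. The map $x\mapsto xv$ is a closed element of $\Omega^1(X)$, and hence is exact. By Lemma \ref{lem:poly}, it equals $x\mapsto xq$ for a $G$-fixed $q\in X$, which we may take to be even. Then $v-q$ splits the extension.

Now let $Y\to X$ be any surjection, with kernel $Y'$. The module $\Hom_\C(X,Y')$ also satisfies the hypothesis. By the previous paragraph, $1_X$ lifts to an even invariant element of $\Hom_\C(X,Y)$, which is a splitting.
\end{proof}

\subsection{The homology line bundle}
If $M$ satisfies condition (a) of Theorem \ref{thm:trivial}, then by \eqref{eq:hodge} the lines $H_x(M)$ form a $G_c$-equivariant topological line bundle $\cL$ on $Z$.

\begin{lemma}\label{lem:section}
Suppose that $M$ satisfies \textup{(a)} and that $\cL$ has a continuous, nowhere zero, $G_c$-invariant section. Then $M$ has an even invariant vector which generates $H_x(M)$ for every nonzero homological $x$.
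\end{lemma}

\begin{proof}
Choose a small circle about $0\in\C$ and an invariant neighborhood $O$ of $Z$ on which $\Delta_x$ has one simple eigenvalue inside the circle and all others outside. Over $O$, the integral
\[ e=\frac1{2\pi i}\oint(z-u)^{-1}\,dz \]
is a closed even idempotent in $\Omega^0(\End M)$. Its leading term is the projection onto that eigenline.

Extend the given section to a function $\bP\to M_\ev$, approximate it by a smooth function, and average over $G_c$. Apply $e$ to the result. After shrinking $O$, we obtain an even $f\in\Omega^0(M)$ over $O$ with nowhere zero leading term. At each point, the image of $e$ is free of rank one over the exterior algebra of forms, and $f$ generates it by Nakayama's lemma. Since $De=0$, we have $Df=\theta f$ for a unique $\theta\in\Omega^1(\C)$ over $O$. The form $\theta$ is odd, and $D^2f=0$ gives $D\theta=0$.

For a smooth function $\rho$ on $\mathbb{R}$, define the closed form $\rho(b)$ by the finite Taylor expansion about the leading term $|\Xi|^2$. Choose $\rho$ and $\rho_1$ equal to one near zero, so that $\rho(b)$ is supported in $O$ and $\rho=1$ near the support of $\rho_1$. Then $\rho(b)\theta$ is a closed odd form on all of $\bP$. Applying Lemma \ref{lem:poly} and taking odd parts, we obtain $\rho(b)\theta=D\phi$ for an even $\phi\in\Omega^0(\C)$.

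It follows that $\omega=\rho_1(b)\exp(-\phi)f$ is a closed element of $\Omega^0(M)$ on all of $\bP$. By Lemma \ref{lem:poly}, $\omega=v+D\eta$ for a $G$-fixed vector $v$, which we may take to be even. Since $Dv=0$, it is invariant. At a point of $Z$ we have $\Xi=0$, so the leading term of $D\eta$ is in the image of $x$. Hence $v$ is homologous to a nonzero multiple of the leading term of $f$, which generates $H_x(M)$. The claim for all homological $x$ follows by conjugation.
\end{proof}

For the rest of this section, assume the hypotheses of Theorem \ref{thm:trivial}.

\begin{lemma}\label{lem:algebraic}
The restriction $\cL|_{Z_T}$ is a $T$-equivariant algebraic line bundle, in such a way that regular families of cycles in $M$ give regular sections. It is algebraically trivial on $Z_0$.
\end{lemma}

\begin{proof}
Fix $[x_0]\in Z_T$. Consider the Zariski neighborhood of those $[x]\in Z_T$ in which every $T$-weight of $x_0$ occurs. Since $h(x)x=0$, these weights vanish on $h(x)$. Hence $h(x)$ commutes with $x_0^*$, and so $B(x)=xx_0^*+x_0^*x$ commutes with $x$ and induces zero on $H_x(M)$. In particular, zero is an eigenvalue of $B(x)$. It is simple at $x_0$, and thus on a smaller Zariski neighborhood. There, $\ker B(x)$ is an algebraic line bundle of cycles which maps isomorphically to $\cL$.

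The same construction applies to $M^*$. Pairing with the resulting cycles in $M^*$ shows that any regular family of cycles in $M$ is homologous to a regular multiple of a local generator. In particular, the transition functions are regular.

On $Z_0$, conditions (a) and (b) show that $x$ has constant rank on $M_\ev$ and on $M_\odd$. Its kernel $\mathcal{K}$ and image $\mathcal{I}$ are therefore vector bundles. We have $\cL=\mathcal{K}/\mathcal{I}$, and $x$ gives an odd isomorphism $M/\mathcal{K}\to\mathcal{I}\otimes\cO(1)$. Taking Berezinians gives $\cL\cong\cO(\sdim\mathcal{I})$, which is trivial by (b).
\end{proof}

\begin{lemma}\label{lem:power}
For some $m\geq1$, the bundle $\cL^{\otimes m}$ on $Z$ has a continuous, nowhere zero, $G_c$-invariant section.
\end{lemma}

\begin{proof}
We first show that $\cL$ has degree zero on every curve in $Z_T$. By taking a flat limit under $\gamma$, it suffices to consider irreducible $\gamma$-invariant curves. If $[x]\in Z_T$ is fixed by $\gamma$, then $h(x)\in\ft$ has nonzero $\gamma$-weight, so $h(x)=0$. Thus a pointwise fixed curve lies in $Z_0$, where $\cL$ is trivial. Any other invariant curve is an orbit closure. On it, the degree is proportional to the difference of the weights of $\cL$ at the two ends, and these vanish by (c).

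A numerically trivial line bundle on a projective scheme has a power which is algebraically equivalent to zero \cite[Section 9.6]{Kleiman}. Hence $c_1(\cL)=0$ in $H^2(Z_T;\Q)$. On each connected component of $Z_T$, the rational $T_c$-equivariant Chern class therefore comes from $H^2(BT_c;\Q)$. The component contains a $T$-fixed point, at which the weight of $\cL$ is zero by (c). So this class vanishes as well.

Next, we claim that $H^2_{G_c}(Z;\Q)\to H^2_{T_c}(Z_T;\Q)$ is injective; compare \cite{Baird}. Let $N_c$ be the normalizer of $T_c$ in $G_c$, and consider the surjection $G_c\times_{N_c}Z_T\to Z$. Its fiber over $[x]$ is the space of maximal tori in the centralizer of $h(x)$ in $G_c$. This centralizer is connected, so the fiber is rationally acyclic. The Vietoris-Begle theorem gives $H^2_{G_c}(Z;\Q)\cong H^2_{N_c}(Z_T;\Q)$, and the claim follows because $N_c/T_c$ is finite.

The compact semialgebraic $G_c$-set $Z$ is a finite $G_c$-CW complex \cite{ParkSuh}. Thus the equivariant Chern class of $\cL$ is torsion in $H^2_{G_c}(Z;\Z)$. This class determines an equivariant line bundle up to isomorphism \cite{HY}, which proves the lemma.
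\end{proof}

To remove the exponent, we use the moment map $\mu$ for the action of $G_c$ on $\bP$. The downward gradient flow of $|\mu|^2$ gives an equivariant deformation retraction of the semistable locus $\bP^{ss}$ onto $\mu^{-1}(0)$, and $\mu^{-1}(0)/G_c$ is homeomorphic to the quotient variety $\bP/\!/G$ \cite{Kirwan, Lerman}.

\begin{lemma}\label{lem:ss}
The set $Z^{ss}=Z\cap\bP^{ss}$ contains $Z\setminus Z_0$, and every covering space of $Z^{ss}/G_c$ is trivial.
\end{lemma}

\begin{proof}
If $h(x)$ is semisimple and nonzero, then its orbit closure misses zero, and so the same holds for $x$. This proves the first claim.

If $\mu([x])=0$, then $|h(x)^*x|^2=\langle[h(x),h(x)^*]x,x\rangle=0$, so $\mu^{-1}(0)\subset Z$. The flow also preserves $Z$. Indeed, for $[x]\in Z$, the real and imaginary parts of $h(x)$ generate a compact torus which fixes $x$. This torus fixes the whole flow line, and so centralizes the values of $\mu$ along it. The flow line therefore has the form $[g_tx]$, with $g_t$ in the centralizer of the torus, and $h(g_tx)=h(x)$.

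Thus $Z^{ss}/G_c$ deformation retracts onto $\bP/\!/G$. If nonempty, this variety is normal, projective, and unirational. A resolution of it is simply connected \cite{Serre}, and by normality so is the variety itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trivial}]
By Lemmas \ref{lem:power} and \ref{lem:section}, some $M^{\otimes m}$ has an invariant vector $v$ which generates $\cL^{\otimes m}$ everywhere. The $m$th roots of $[v]$ in $\cL$ form a $G_c$-equivariant cyclic cover of $Z$. By (c), it descends to a cover of $Z/G_c$.

Let $\sigma$ be a regular trivialization of $\cL$ on $Z_0$. Then $[v]/\sigma^m$ is a regular function on a projective variety, so it is locally constant. After rescaling on each component, $\sigma$ is a section of the cover. It is invariant because $G_c$ is connected. It therefore extends to a section $\sigma_0$ over an open neighborhood $O_0$ of the compact set $Z_0/G_c$. By Lemma \ref{lem:ss}, the cover also has a section $\sigma_1$ over $O_1=Z^{ss}/G_c$, and $O_0\cup O_1=Z/G_c$.

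On the overlap, $\sigma_1=\exp(i\kappa)\sigma_0$ for a locally constant real function $\kappa$. Let $\rho_0,\rho_1$ be a partition of unity subordinate to $O_0,O_1$. The sections $\exp(i\rho_1\kappa)\sigma_0$ and $\exp(-i\rho_0\kappa)\sigma_1$ agree on the overlap, and define a nowhere zero invariant section of $\cL$.

Lemma \ref{lem:section} now gives an inclusion $\C\to M$ which induces an isomorphism on $H_x$ for every nonzero homological $x$. By the long exact sequence and Proposition \ref{prop:proj}, its cokernel is projective. Hence it splits.
\end{proof}

\section{Homomorphisms}\label{sec:homs}
Let $R$ be as in Section \ref{sec:minimal}. Call a homomorphism $\varphi\co\fL(R)\to\Z$ \emph{bounded} if $|\varphi(b)|\leq\frac12(\rk(b)-1)$ for all $b$. Our main technical result is the following.

\begin{theorem}\label{thm:homs}
If $a\in\fL(R)$ and $\rk(2a)>1$, then some bounded homomorphism is nonzero on $a$.
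\end{theorem}

\noindent
We first derive its consequences.

\begin{corollary}\label{cor:free}
The group $\fL(R)$ is the direct sum of a free abelian group and a group killed by two.
\end{corollary}

\begin{proof}
Let $P(a)\in\Z^2$ be the sum of the bigradings of the generators of $C_a$, with signs given by their parities. The proof of Lemma \ref{lem:additive} applies to either grading operator in the system of Lemma \ref{lem:tosystem}, so $P$ is a homomorphism. Let $\Phi$ be the set of bounded homomorphisms. Together, $P$ and evaluation define a homomorphism
\[ \fL(R)\to\Z^2\oplus\{\text{bounded functions }\Phi\to\Z\}. \]
The bounded integer-valued functions on any set form a free abelian group \cite{Nobeling}. Thus the image is free, and so it splits off. If $a$ is in the kernel, then $C_{2a}$ has a single generator by Theorem \ref{thm:homs}. Its bigrading is $P(2a)=0$, so $2a=0$.
\end{proof}

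\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:detect}]
Theorem \ref{thm:detect} follows from Theorem \ref{thm:homs} and \eqref{eq:rankone}. By Corollary \ref{cor:free}, the torsion subgroup of the countable group $\fL$ is killed by two, and the quotient by it is free. The torsion subgroup is infinite by Example \ref{ex:bowtie}. The quotient has infinite rank by Proposition \ref{prop:psi} and Example \ref{ex:torus}.
\end{proof}

Theorem \ref{thm:homs} reduces to a statement about systems.

\begin{proposition}\label{prop:systems}
Let $\cE$ be a system on $S$, and suppose that $a,2a\in S$ and $\dim E_{2a}>1$. Then there is an additive function $\varphi\co S\to\Z$ with $\varphi(a)\neq0$ and $|\varphi(b)|\leq\frac12(\dim E_b-1)$ for all $b\in S$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:homs}]
The functions $\varphi\co\fL(R)\to\Z$ with $\varphi(a)\neq0$ and $|\varphi(b)|\leq\frac12(\rk(b)-1)$ for all $b$ form a product of finite sets, and hence a compact space. Additivity on a finite set $S$ containing $a$ and $2a$ is a closed condition. It can be satisfied, by Lemma \ref{lem:tosystem} and Proposition \ref{prop:systems}. By compactness, some $\varphi$ is additive on every $S$.
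\end{proof}

\subsection{Closed systems}
Fix the graded spaces $E_b$ for $b\in S$. Let $\cGL$ be the product of their general linear supergroups. It has Lie superalgebra $\fgl=\bigoplus\End(E_b)$ and even part
\[ \bG=\prod_b GL\big((E_b)_\ev\big)\times GL\big((E_b)_\odd\big). \]
The maps $p$ and $i$ of a system form a vector $t$ of degree zero in a $\cGL$-module $\bT$, which is a direct sum of words. We say that the system is \emph{closed} if the orbit $\bG t$ is closed.

\begin{lemma}\label{lem:closed}
For every system, there is a closed system with the same graded spaces.
\end{lemma}

\begin{proof}
Each formula for a contraction defines a $\bG$-equivariant polynomial function of $t$. Thus (S1)--(S3) are closed invariant conditions. Choose Hermitian metrics for which the graded pieces are orthogonal. Replace $t$ by a shortest vector in the closure of its orbit under the degree-preserving subgroup of $\bG$. This is again a system. For $A\in\fgl_\ev$ of degree zero, minimality gives $\langle At,t\rangle=0$. The same holds for $A$ of nonzero degree, by orthogonality. The Kempf-Ness theorem \cite{KN} now shows that $\bG t$ is closed.
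\end{proof}

Fix a closed system. The stabilizer $G\subset\bG$ of $t$ is reductive, by Matsushima's criterion. Let $\fv\subset\fgl_\odd$ be the annihilator of $t$, and let $h(x)=x^2$. These define a quasireductive supergroup $\cG$, which acts on all words and commutes with all contractions. Let $\cG^0$ be obtained by replacing $G$ with its identity component $G^0$. The grading defines a cocharacter $\gamma$ of $G^0$ whose weights on $\fv$ are odd. The differentials on the system are exactly the homogeneous $y\in\fv$ with $h(y)=0$.

\begin{lemma}\label{lem:lift}
Let $X$ be a word in a closed system. Let $f\co X\to X$ be a map of $\cG^0$-modules which factors through a projective $\cG^0$-module. Then the average of the conjugates of $f$ under $G/G^0$ is a contraction.
\end{lemma}

\begin{proof}
Let $A$ be the superalgebra of polynomial functions on $\bT$. Let $B$ be the superalgebra of regular functions on $\cGL$ which are invariant under right translation by $\cG$. We first show that the map $A\to B$ induced by $g\mapsto gt$ is surjective.

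Filter $A$ and the functions on $\cGL$ by the powers of the ideals generated by odd elements. These filtrations are finite. Using left-invariant derivations, the associated graded of the functions on $\cGL$ is the algebra of regular maps $\bG\to\Lambda(\fgl_\odd^*)$. For the induced filtration on $B$, invariance under $\fv$ and $G$ gives
\[ \gr B\subset\Gamma(\bG/G;\Lambda\mathcal{N}^*),\qquad\text{where }\ \mathcal{N}=\bG\times_G(\fgl_\odd/\fv). \]
The map $(g,y)\mapsto(gt,gyt)$ identifies $\bG/G$ with a closed subvariety of $\bT_\ev$, and $\mathcal{N}$ with a subbundle of the trivial bundle with fiber $\bT_\odd$. Hence $\gr A=\C[\bT_\ev]\otimes\Lambda(\bT_\odd^*)$ surjects onto $\Gamma(\bG/G;\Lambda\mathcal{N}^*)$. It follows that $A\to B$ is surjective.

Now let $Y$ be the module induced from the $\bG$-representation $\End(X)$ to $\cGL$. This is a finite-dimensional projective $\cGL$-module, with a surjection $\pi\co Y\to\End(X)$. Suppose that $f$ factors through the projective $\cG^0$-module $Q$. Then the map $\C\to\End(X)$ given by $f$ factors through the projective module $Q\otimes Q^*$, so it lifts to $Y$. Averaging, we find an even $\cG$-invariant $w\in Y$ such that $\pi(w)$ is the average of $f$.

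The function $g\mapsto gw$ is a $\cGL$-equivariant map $Y^*\to B$. Since $Y^*$ is projective, this map lifts to $A$. That is, there is a $\cGL$-equivariant polynomial $F\co\bT\to Y$ with $F(t)=w$. By polarization, $\pi F(t)$ is a sum of values of equivariant linear maps $\bT^{\otimes n}\to\End(X)$ at $t^{\otimes n}$. The first fundamental theorem for general linear supergroups \cite{Sergeev, BR} states that the $\cGL$-equivariant maps between words are spanned by those built from permutations, evaluations, and coevaluations. Hence $\pi(w)$ is a contraction.
\end{proof}

We also need to pass from differentials to arbitrary homological elements.

\begin{lemma}\label{lem:inhom}
Let $X$ be a $\cG^0$-module summand of a word in a closed system. Suppose that
\[ \dim H_x(X)=\sdim X\qquad\text{and}\qquad\delta_x(X)=0 \]
whenever $x$ is a nonzero differential. Then the same holds for every nonzero homological $x\in\fv$.
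\end{lemma}

\begin{proof}
After conjugating by $G^0$, we may assume that $h(x)$ commutes with $\gamma$, that is, has degree zero. Let $y$ and $y'$ be the lowest and highest homogeneous components of $x$, of degrees $m\leq m'$. These degrees are nonzero, so $y^2=y'^2=0$. If $m=m'$, then $x$ is a differential, so assume $m<m'$.

The decomposition $X=X^\circ\oplus x^2X$ is graded, and is preserved by $y$. Since $y$ is a limit of rescaled $\gamma$-conjugates of $x$, its ranks on $X^\circ_\ev$ and $X^\circ_\odd$ are at most those of $x$. Therefore
\[ \sdim X\leq\dim H_x(X)\leq\dim H_y(X^\circ)\leq\dim H_y(X)=\sdim X. \]
Equality holds throughout. Thus $H_y(X^\circ)=H_y(X)$, and the ranks agree, so that $\delta_y(X^\circ)=\delta_x(X)$. Applying Lemma \ref{lem:homological} (4) to both $X^\circ$ and $X$ gives
\[ \chi'(X^\circ)=\chi'(X)+m\,\delta_x(X). \]
The same argument gives this equation with $m'$ in place of $m$. Hence $\delta_x(X)=0$.
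\end{proof}

\subsection{Proof of Proposition \ref{prop:systems}}
We use induction on $\sum_b\dim E_b$. By Lemma \ref{lem:closed}, we may assume that $\cE$ is closed. Write $W=E_a$ and $E=E_{2a}$, and suppose that the desired function does not exist.

Let $y$ be a nonzero differential. By Lemma \ref{lem:count}, we must have $\delta_y(W)=0$, and so $\delta_y(E)=0$. The system $H_y(\cE)$ is strictly smaller than $\cE$, and a function as in the proposition for $H_y(\cE)$ would also serve for $\cE$. Hence $\dim H_y(E)=1$ by induction.

The maps $p_{a,a}$ and $i_{a,a}$ induce contractions $W\to W^*\otimes E\to W$. Their composite is a partial supertrace of $i_{a,a}\,p_{a,a}$, so it has supertrace one and is invertible by (S3). Thus
\begin{equation}\label{eq:split}
W^*\otimes E\cong W\oplus Q
\end{equation}
for a $\cG$-module $Q$ with $\sdim Q=0$. By Lemma \ref{lem:homological} (2), for every homological $x$ we have
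\begin{equation}\label{eq:delta}
\delta_x(Q)=\delta_x(E)-2\delta_x(W).
\end{equation}
For each nonzero differential $y$, comparing dimensions in \eqref{eq:split} gives $H_y(Q)=0$, and \eqref{eq:delta} gives $\delta_y(Q)=0$. Lemma \ref{lem:inhom} therefore applies to both $E$ and $Q$. Using \eqref{eq:delta} again, we find that for every nonzero homological $x$,
\[ H_x(E)\text{ is an even line},\qquad H_x(Q)=0,\qquad\delta_x(E)=\delta_x(W)=0. \]

Suppose that $g\in G^0$ satisfies $gx\in\C x$, and let $\lambda$ be its eigenvalue on $H_x(E)$. By \eqref{eq:split}, there is a $g$-equivariant isomorphism $H_x(W)^*\otimes H_x(E)\cong H_x(W)$. Since $\sdim H_x(W)=1$, taking Berezinians and using Lemma \ref{lem:homological} (3) gives
\[ \lambda=\Ber(g|H_x(W))^2=\Ber(g|W)^2. \]
The character $g\mapsto\Ber(g|W)^{-2}$ defines an even one-dimensional $\cG^0$-module, because $\str(x^2|W)=0$ for all $x\in\fv$. Let $M$ be its tensor product with $E$. We have shown that $M$ satisfies conditions (a), (b), and (c) of Theorem \ref{thm:trivial}. There are now two cases.

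\begin{enumerate}
\item Suppose that $\fv$ contains a nonzero homological element. By Theorem \ref{thm:trivial}, $E$ is the sum of an even line and a projective $\cG^0$-module. The latter is nonzero because $\dim E>1$. The projection onto it has supertrace zero and positive ordinary trace. Its average over $G/G^0$ has the same two traces, and is a contraction by Lemma \ref{lem:lift}. By (S3) the average is nilpotent, which is impossible.

\item Suppose that $\fv$ contains no nonzero homological element. By Proposition \ref{prop:proj}, every $\cG^0$-module is projective. Since $\sdim E=1$, evaluation followed by coevaluation is an idempotent contraction $e$ of $E\otimes E^*$, with rank one and $\str e=1$. Its kernel is nonzero, so $\str\co\End(\ker e)\to\C$ is a surjection of modules, and it splits. This gives a $\cG^0$-module endomorphism $f$ of $E\otimes E^*$ with $fe=0$ and $\str f=1$. Its average has the same properties, and is a contraction by Lemma \ref{lem:lift}. This contradicts (S2).
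\end{enumerate}
Both cases are impossible, which proves the proposition. \qed

\section{Splitting and divisibility in the concordance group}\label{sec:apps}
We now return to knots, using the homomorphism of Proposition \ref{prop:conc}.

\begin{proof}[Proof of Theorem \ref{thm:split}]
The subgroup $\cC_0$ is the preimage of the elements of $\fL$ killed by two. By Theorem \ref{thm:main}, $\mathcal{A}/(\mathcal{A}\cap\cC_0)$ embeds in a free abelian group. It is therefore free, and the quotient map splits. For $\mathcal{A}=\cC$, the quotient has infinite rank by Example \ref{ex:torus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
By hypothesis, $[K]\neq0$. Suppose that $[K]=n[J]$. If $2[J]=0$, then $n$ is odd and $K\in\cC_0$. Otherwise, Theorem \ref{thm:detect} gives a homomorphism $\varphi$ with $\varphi([J])\neq0$, and
\[ n\leq|\varphi([K])|\leq\tfrac12\big(\rk([K])-1\big)\leq\tfrac12\big(\dim\HFKhat(K)-1\big). \]
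This proves (1). Part (2) holds because every nonzero element of $\fL$ has order two or infinite order.
\end{proof}

\section{Further Remarks}\label{sec:further}

\subsection{Other coefficient rings}
Theorem \ref{thm:homs} and Corollary \ref{cor:free} apply to the ground ring $\C[x,a_1,\dots,a_{n-1}]$ of equivariant $\mathfrak{sl}_n$ homology. The concordance invariants $S_n(K)$ of Lewark-Lobb \cite{LewarkLobb} are minimal complexes over this ring. They therefore also lie in a group which is free modulo elements of order two.

Characteristic zero is used in the analysis of Section \ref{sec:super} and in the invariant theory of Lemma \ref{lem:lift}. We do not know a substitute for either.

\begin{question}
Is the local equivalence group over $\F_2[U,V]$ free modulo torsion? What is its torsion subgroup?
\end{question}

\subsection{Realizability}
By Theorem \ref{thm:main} and Example \ref{ex:torus}, the image of $\cC$ in $\fL$ is isomorphic to $\Z^\infty\oplus(\Z/2\Z)^r$ for some $0\leq r\leq\infty$. We have not determined $r$. By Lemma \ref{lem:minimal}, a class is killed by two exactly when its minimal complex is self-dual.

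\begin{question}
Is there a knot in $S^3$ whose minimal complex is nontrivial and self-dual?
\end{question}

\noindent
If there is none, then every knot with $V_0(K)>0$ is detected by a homomorphism $\cC\to\Z$.

\end{document}
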